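\documentclass[letterpaper,11pt]{amsart}

\usepackage[margin=1.2in]{geometry}
\usepackage{amsmath,amsthm,amssymb}
\usepackage[colorlinks]{hyperref}

\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{definition}
\newtheorem{eg}[thm]{Example}

\def\Z{{\mathbf Z}}
\def\Q{{\mathbf Q}}
\def\R{{\mathbf R}}
\def\C{{\mathbf C}}
\def\P{{\mathbf P}}
\def\one{{\mathbf 1}}
\def\be{{\mathbf e}}
\def\cA{\mathcal{A}}
\def\cB{\mathcal{B}}
\def\cD{\mathcal{D}}
\def\cL{\mathcal{L}}
\def\cO{\mathcal{O}}
\newcommand{\spn}[1]{\langle #1\rangle}

\begin{document}

\begin{abstract}
We show that a smooth quasi-projective variety homeomorphic to the complement of an irreducible hyperplane arrangement in $\P^n$ is isomorphic to the complement of an arrangement with the same intersection lattice. In particular, the manifold $M_{0,m}$ has a unique quasi-projective structure. The main tool is the $\chi_y$-genus with rational coefficients along the boundary: we express its Fourier coefficients in terms of the tropicalization, and deduce that the Hadwiger invariants of the tropicalization of a smooth very affine variety are topological invariants.
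\end{abstract}

\title{Topological rigidity of complements of hyperplane arrangements}
\author{Claude}
\date{Autonomous unpublished manuscript}

\maketitle

\section{Introduction}

Let $U$ be a smooth quasi-projective complex variety. Each class $\alpha\in H^1(U,\Q)$ defines a local system of finite order, and the Hodge filtration on its cohomology gives a polynomial $\chi_y(U,\alpha)$, the \emph{twisted $\chi_y$-genus}. For the complement of a hypersurface, this is the most basic numerical invariant of the filtered $\cD$-modules that define the Hodge ideals of $\Q$-divisors \cite{MP}. Dirks and Musta\c{t}\u{a} \cite{DM} showed that for a reduced hyperplane arrangement, the Hilbert series of the Hodge ideals carry the same information as the Poincar\'{e} polynomial, and they asked what happens for rational coefficients. We study here what the rational coefficients remember about $U$ when they are all allowed to vary.

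Our starting point is that the generic Fourier coefficients of the periodic function $\alpha\mapsto\chi_y(U,\alpha)$ can be read off from the tropicalization of $U$. On the other hand, for $y=1$ this function is a signature. It follows that certain signed counts of cones in the tropicalization, its \emph{Hadwiger invariants}, only depend on the topology of $U$. This holds in particular for every smooth very affine variety; see Theorem~\ref{thm_invariance}.

We apply this to the complement $U_{\cA}$ of an arrangement $\cA$ of distinct hyperplanes in $\P^n$, with $n\geq 1$. We say that $\cA$ is \emph{irreducible} if its linear forms span a space of dimension $n+1$ and cannot be divided into two nonempty sets spanning complementary subspaces. We denote the intersection lattice by $L(\cA)$.

\begin{thm}\label{thm_main}
Let $\cA$ be an irreducible hyperplane arrangement in $\P^n$ and let $V$ be a smooth quasi-projective variety. If $V$ is homeomorphic to $U_{\cA}$, or just properly homotopy equivalent to it, then $V$ is isomorphic as an algebraic variety to $U_{\cB}$, for an arrangement $\cB$ in $\P^n$ with $L(\cB)\simeq L(\cA)$.
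\end{thm}

Note that $V$ is not assumed to be affine or rational, and that $U_{\cA}$ need not be aspherical. When the lattice determines the arrangement, the algebraic structure is unique. The braid arrangement gives the following

\begin{cor}\label{cor_main}
If $m\geq 4$, then every smooth quasi-projective variety homeomorphic to the moduli space $M_{0,m}$ is isomorphic to $M_{0,m}$.
\end{cor}

The closest earlier result that we know is the theorem of Jiang and Yau \cite{JY}: two line arrangements in $\P^2$ with homeomorphic complements have isomorphic lattices. Its proof uses the classification of graph $3$-manifolds. Theorem~\ref{thm_main} holds in every dimension and compares $U_{\cA}$ with all smooth quasi-projective varieties. In this respect it is an analogue of the characterizations of $\P^n$ by Hirzebruch--Kodaira and Yau \cite{HK,Yau} and of $\C^2$ by Ramanujam \cite{Ram}.

The statement cannot be much improved. It fails for reducible arrangements, and it fails for ordinary homotopy equivalences (see Example~\ref{eg_sharp}, and also \cite{Falk}). Arrangements that are joined by a family with constant lattice have diffeomorphic complements \cite{Randell}. Finally, for $n\geq 3$ the same variety can be the complement of arrangements with different lattices (see Example~\ref{eg_product} and \cite{EF}).

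Some of our ingredients have precedents. Computing Hodge numbers of cyclic covers by Riemann--Roch is standard; for arrangements, see \cite{BS}. Hodge theory with varying coefficients was recently applied to arrangements in \cite{DY}, and the Hodge--Riemann relations on cyclic covers in \cite{XYZ}. Lev and Liu \cite{LL} recovered the Hadwiger invariants of a polytope from its Fourier transform, and Babaee and Huh \cite{BH} used the Hodge index theorem to show that certain tropical surfaces are not algebraic. Our method does not decide whether the whole tropicalization of an arbitrary very affine variety with finite stabilizer is, up to signs, a topological invariant.

The next two sections contain preliminaries, on weighted cones and on tropicalization. The invariance of the Hadwiger invariants is proved in Section~4. These invariants allow for much cancellation, and in Section~5 we use Kawamata--Viehweg vanishing to exclude it when all top logarithmic forms come from the torus. Theorem~\ref{thm_main} and its corollary are proved in Section~6, and Section~7 contains some examples.

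\section{Weighted cones and Hadwiger invariants}

Let $L$ be an $n$-dimensional real vector space with a lattice $L_{\Z}$. All cones are convex, rational and polyhedral, and $\spn{\sigma}$ denotes the linear span of $\sigma$. A \emph{weight} on $L$ is an integer combination of indicator functions of cones, taken up to sets of measure zero. If $n=0$, this is just an integer. The support of a weight is a finite union of closed $n$-dimensional cones.

The \emph{germ} of a weight $\mu$ at $p\in L$ is the weight $\mu_p(q)=\lim_{\epsilon\to 0^+}\mu(p+\epsilon q)$. It is invariant under translation by $\R p$. When $p\neq 0$ is rational, we usually view it as a weight on $L/\R p$. A weight is \emph{cylindrical} if it is invariant under translation by some line.

Given a basis $\be=(e_1,\ldots,e_n)$ of $L_{\Z}$, the \emph{Hadwiger invariant} $h_{\be}(\mu)\in\Z$ is defined recursively. If $n=0$, it is $\mu$ itself. Otherwise
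$$h_{\be}(\mu)=h_{(\overline{e}_2,\ldots,\overline{e}_n)}(\mu_{e_1}-\mu_{-e_1}),$$
where $\overline{e}_i$ is the image of $e_i$ in $L/\R e_1$. Two properties follow immediately by induction on $n$. First, all Hadwiger invariants of a cylindrical weight vanish. Second, if $\sigma$ is a pointed $n$-dimensional cone, then $h_{\be}(\one_{\sigma})=\pm 1$ if each $\spn{e_1,\ldots,e_k}$ is the span of a face of $\sigma$, and $h_{\be}(\one_{\sigma})=0$ otherwise.

\begin{lem}\label{lem_limit}
Let $v_1,\ldots,v_n$ generate a subgroup of finite index $m$ in $L_{\Z}$, let $C$ be the cone they span, and let $v_1^*,\ldots,v_n^*$ be the dual basis. We have
$$m\cdot h_{\be}(\one_C)=\lim\frac{s_1\cdots s_n}{\prod_{i=1}^nv_i^*(s_1e_1+\cdots+s_ne_n)},$$
where the $s_k$ are positive and all ratios $t_k=s_{k+1}/s_k$ tend to $0$.
\end{lem}

\begin{proof}
Let $k(i)$ be the least $k$ such that $v_i^*(e_k)\neq 0$, and put $c_i=v_i^*(e_{k(i)})$. The fraction is asymptotic to
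$$(c_1\cdots c_n)^{-1}\prod_{j=1}^{n-1}t_j^{\,n-j-\#\{i\mid k(i)>j\}}.$$
The exponents are nonnegative since the $v_i^*$ are linearly independent. They all vanish if and only if, after reordering, $k(i)=i$ for all $i$. This means that $\spn{e_1,\ldots,e_i}=\spn{v_1,\ldots,v_i}$ for all $i$. In this case $|c_1\cdots c_n|=1/m$ and $h_{\be}(\one_C)$ is the sign of $c_1\cdots c_n$.
\end{proof}

We define \emph{sharp} weights by induction on $n$. A weight $\mu$ is sharp if $\mu\geq 0$ and, for every nonzero $v\in L_{\Z}$, the following hold:
\begin{enumerate}
\item[a)] At least one of $\mu_v$ and $\mu_{-v}$ is zero.
\item[b)] The weight $\mu_v$ on $L/\R v$ is sharp or cylindrical.
\end{enumerate}
A \emph{flip} of a pointed $n$-dimensional cone $\sigma$ is a linear map $g\colon L\to L$ that acts by $1$ or $-1$ on each ray of $\sigma$. A flip preserves the span of every face.

\begin{lem}\label{lem_sharp}
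For a sharp weight $\mu$, the following hold:
\begin{enumerate}
\item[i)] If $\mu\neq 0$, then $h_{\be}(\mu)\neq 0$ for some $\be$.
\item[ii)] If $\sigma$ is a pointed $n$-dimensional cone such that $|h_{\be}(\mu)|=|h_{\be}(\one_{\sigma})|$ for all $\be$, then $\mu=\one_{g\sigma}$ for a flip $g$ of $\sigma$.
\end{enumerate}
\end{lem}

\begin{proof}
Both assertions are clear for $n\leq 1$. We assume $n\geq 2$ and argue by induction. If $K$ is the support of $\mu$, then condition a) gives $K\cap(-K)\subseteq\{0\}$. For a nonzero $p\in K$, let $W_p\subseteq L$ be the space of translations preserving $\mu_p$. We call $p$ a \emph{vertex} if $W_p=\R p$.

We first show that if $p$ is not a vertex, then $\mu_p$ is a germ of $\mu_q$ for some nonzero $q\in K$ with $W_q\subsetneq W_p$. The set $O=\{p'\in W_p\smallsetminus\{0\}\mid\mu_{p'}=\mu_p\}$ is open in the connected set $W_p\smallsetminus\{0\}$ and does not contain $-p$. It thus has a boundary point $q\neq 0$. For $p'\in O$ near $q$, the weight $\mu_{p'}$ is the germ of $\mu_q$ at $p'-q$. This gives $W_q\subseteq W_p$, and equality would imply $q\in O$. By iterating, we see that every nonzero germ of $\mu$ away from the origin is a germ of $\mu_v$ for some vertex $v$.

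If $v$ is a vertex, then $\mu_v$ is nonzero and sharp on $L/\R v$, while $\mu_{-v}=0$. By induction, we have $h_{\be}(\mu)\neq 0$ for some $\be$ with $e_1\in\R v$. This proves i).

In the setting of ii), it follows that the vertices lie precisely on the lines spanned by the rays of $\sigma$. Hence for every ray generator $v$ of $\sigma$, there is a unique sign $\epsilon_v$ such that $\epsilon_vv$ is a vertex. By induction, the germ at this vertex is the indicator function of a flip of the image of $\sigma$ in $L/\R v$. All nonzero germs away from the origin are therefore indicator functions of convex cones. Thus $\mu=\one_K$ and $K$ is locally convex away from the origin.

Intersect $K$ with a round sphere. A shortest path in this set is locally a great circle, by local convexity. Its length is less than $\pi$, since there are no antipodal points. Hence the closure of each connected component of $K\smallsetminus\{0\}$ is a pointed convex cone, whose rays consist of vertices. Suppose that such a cone contains $\epsilon_vv$, and that $v$ and $w$ generate a two-dimensional face of $\sigma$. By looking at the germ at $\epsilon_vv$, we see that our cone has a face spanning $\spn{v,w}$. The second ray of this face must be generated by $\epsilon_ww$. Since any two rays of $\sigma$ are connected by a chain of two-dimensional faces, there is only one component, and $K$ is the cone generated by all $\epsilon_vv$.

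Let $L_{\pm}$ be the span of the $v$ with $\epsilon_v=\pm1$. If a linear function $\lambda$ defines a facet of $\sigma$, then it also defines a facet of $K$, as we see at a vertex in $\ker\lambda$. Therefore all $v$ with $\lambda(v)\neq 0$ have the same sign $\epsilon_v$, and $\lambda$ vanishes on $L_+$ or on $L_-$. Since $\sigma$ is pointed, we get $L=L_+\oplus L_-$. We take $g$ to be $\pm1$ on $L_{\pm}$.
\end{proof}

\section{Tropicalization and logarithmic forms}

All varieties are complex and irreducible. Let $X$ be a smooth projective variety of dimension $n$ and let $E=\sum_iE_i$ be a simple normal crossing divisor. Suppose that we are given a vector $v_i$ in a lattice $N$ for each $E_i$. A \emph{corner} is a point $x$ lying on $n$ components of $E$ whose vectors $v_{x,1},\ldots,v_{x,n}$ are linearly independent. We write $C_x$ for the cone generated by these vectors, and $m_x$ for the index in $N\cap\spn{C_x}$ of the group they generate. On every $n$-dimensional rational subspace $L\subseteq N_{\R}$ we then have a weight and a rational function
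\begin{equation}\label{eq_mu}
\mu_L=\sum_{\spn{C_x}=L}m_x\one_{C_x}\qquad\text{and}\qquad
\Phi_L=\sum_{\spn{C_x}=L}\frac{1}{v_{x,1}^*\cdots v_{x,n}^*}.
\end{equation}
By Lemma~\ref{lem_limit}, the function $\Phi_L$ determines the Hadwiger invariants of $\mu_L$.

We use this construction in two situations. In the first one, $U=X\smallsetminus E$, the lattice $N$ is $H_1(U,\Z)$ modulo torsion, and $v_i$ is the class of a meridian around $E_i$. We then write $\mu_L(U)$ and $\Phi_L(U)$, the compactification being understood.

In the second one, $T$ is a torus with cocharacter lattice $N$ and character lattice $M$, and $f\colon X\dashrightarrow T$ is a rational map, generically finite onto its image. We write $f^m$ for the pull-back of $m\in M$, and $Z_f\subseteq T$ for the closure of the image. A \emph{model} of $f$ is a pair $(X,E)$ as above such that $f$ is regular on $X\smallsetminus E$; here $X$ may be replaced by a birational variety. The vectors are defined by $\spn{m,v_i}={\rm ord}_{E_i}(f^m)$, and we denote the weights by $\mu_L(f)$. The model is \emph{proper} if $X\smallsetminus E\to T$ is proper. We get proper models by resolving the map to a projective toric compactification of $T$.

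\begin{lem}\label{lem_trop}
The weights $\mu_L(f)$ do not depend on the model. They are the multiplicities of the tropical variety of $Z_f$, multiplied by the degree of $X\dashrightarrow Z_f$.
\end{lem}

\begin{proof}
Let $w\in L$ lie in no smaller rational subspace. Let $\nu$ be a real valuation of $\C(X)$, trivial on $\C$, with $\nu(f^m)=\spn{m,w}$ for all $m$. If the $z_i$ are local equations of the components of $E$ through the center of $\nu$, then $w=\sum\nu(z_i)v_i$. It follows that the center is a corner $x$ with $\spn{C_x}=L$ and $w\in C_x$, and that the $\nu(z_i)$ are linearly independent over $\Q$. Hence $\nu$ is a monomial valuation, and $m_x$ is the index of $\spn{M,w}$ in its value group. Conversely, every such corner gives exactly one such valuation. Therefore $\mu_L(f)(w)$ is independent of the model.

We may thus assume that $X\smallsetminus E$ is closed in its intrinsic torus. For this embedding, (\ref{eq_mu}) is the multiplicity formula of geometric tropicalization \cite{Cueto}. Up to a translation, $f$ is the restriction of a homomorphism of tori. We conclude using the Sturmfels--Tevelev formula \cite{ST}, which says that tropicalization commutes with push-forward of cycles by such homomorphisms.
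\end{proof}

In particular, the weights $\mu_L(f)$ satisfy the balancing condition, and they are all cylindrical if the stabilizer of $Z_f$ in $T$ is infinite.

We identify $\wedge^nM_{\C}$ with the space of invariant $n$-forms on $T$. If $\eta$ is such a form, then $f^*\eta\in H^0\big(X,\omega_X(E)\big)$, and $f^*\eta$ has no pole along the $E_i$ with $v_i=0$. For a primitive $v\in N$, let $T/v$ be the quotient of $T$ by the corresponding one-parameter subgroup. If $v_i=k_iv$, then $f$ induces a rational map $f_i\colon E_i\dashrightarrow T/v$, and
\begin{equation}\label{eq_residue}
{\rm Res}_{E_i}(f^*\eta)=k_i\cdot f_i^*(\iota_v\eta),
\end{equation}
where $\iota_v$ denotes contraction. The iterated residue of $f^*\eta$ at a point of $E_{i_1}\cap\cdots\cap E_{i_n}$ is $\pm\spn{\eta,v_{i_1}\wedge\cdots\wedge v_{i_n}}$.

\begin{lem}\label{lem_extension}
Suppose that $X$ has a morphism to a projective toric variety that is generically finite onto its image and whose image meets the torus. Let $D$ be the reduced inverse image of the toric boundary. If $G\not\subseteq D$ is a prime divisor such that $D+G$ has simple normal crossings, then the residue map
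$$H^0\big(X,\omega_X(D+G)\big)\to H^0\big(G,\omega_G(D\vert_G)\big)$$
is surjective.
\end{lem}

\begin{proof}
The toric boundary is the support of an effective ample divisor. Its pull-back $A$ is nef and big, and $D=\lceil\epsilon A\rceil$ for $0<\epsilon\ll1$. Hence $H^1\big(X,\omega_X(D)\big)=0$ by Kawamata--Viehweg vanishing.
\end{proof}

\section{The twisted $\chi_y$-genus and the tropicalization}

Let $U=X\smallsetminus E$ be as in the first situation above. Given $\alpha\in H^1(U,\R)={\rm Hom}(N,\R)$, let $\C_{\alpha}$ be the unitary local system with monodromy $\exp(-2\pi i\alpha)$. Let $\cL_{\alpha}$ be its Deligne extension to $X$, whose residue along $E_j$ is the fractional part $\{\alpha(v_j)\}$. We put
$$\chi_y(U,\alpha)=\sum_{p=0}^n\chi\big(X,\Omega_X^p(\log E)\otimes\cL_{\alpha}\big)y^p.$$
We view this as a function on the compact torus ${\rm Hom}(N,\R/\Z)$. For $\gamma\in N$, let $\widehat{\chi}_y(U,\gamma)$ be the coefficient of $\exp(2\pi i\alpha(\gamma))$ in its Fourier series.

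\begin{prop}\label{prop_Fourier}
Let $L\subseteq N_{\R}$ be an $n$-dimensional rational subspace. For all $\gamma$ in a subgroup of finite index of $L\cap N$, and outside finitely many proper subspaces of $L$, we have
$$\widehat{\chi}_y(U,\gamma)=\left(\frac{1+y}{2\pi i}\right)^n\Phi_L(U)(\gamma).$$
\end{prop}

\begin{proof}
If $s_j=\{\alpha(v_j)\}$, then $c_1(\cL_{\alpha})=-\sum_js_j[E_j]$ in $H^2(X,\R)$. Riemann--Roch gives
$$\chi_y(U,\alpha)=\int_X\exp\Big(-\sum_js_j[E_j]\Big)\cdot\sum_p{\rm ch}\big(\Omega_X^p(\log E)\big)y^p\cdot{\rm td}(X).$$
This is a polynomial of degree at most $n$ in the $s_j$. If $|J|=n$, then the coefficient of $\prod_{j\in J}s_j$ is $(-1-y)^n$ times the number of points in $\bigcap_{j\in J}E_j$.

A monomial involving only the $s_j$ with $j\in J$ has Fourier coefficients supported in the span of the corresponding $v_j$. We take $\gamma$ outside all such spans that do not contain $L$. The only monomials that contribute are then the products $\prod_{j\in J}s_j$ for which $(v_j)_{j\in J}$ is a basis of $L$. For each of these we may assume that $\gamma=\sum_{j\in J}k_jv_j$, with nonzero integers $k_j$. Since the $k$th Fourier coefficient of $\{t\}$ is $-1/(2\pi ik)$ for $k\neq 0$, the coefficient of this product at $\gamma$ is $(-2\pi i)^{-n}\prod_jk_j^{-1}$. The formula follows by summing over $J$.
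\end{proof}

Let ${\rm sign}(U,\alpha)$ be the signature of the Hermitian form $i^{n^2}\int_Ua\cup\overline{b}$ on $H^n_c(U,\C_{\alpha})$. The next statement is a version of the Hodge index theorem. It is important for us that the monodromy around some of the $E_j$ may be trivial.

\begin{prop}\label{prop_signature}
If $\alpha$ is rational and the map $H^*_c(U,\C_{\alpha})\to H^*(U,\C_{\alpha})$ is an isomorphism, then ${\rm sign}(U,\alpha)=\chi_1(U,\alpha)$.
\end{prop}

\begin{proof}
Let $U'\to U$ be the cyclic cover defined by $\alpha$ and let $X'$ be the normalization of $X$ in $U'$. This is a projective variety with quotient singularities. Its cohomology is therefore pure and satisfies the hard Lefschetz theorem and the Hodge--Riemann relations. We use an ample class pulled back from $X$.

Taking eigenspaces in $H^*_c(U')\to H^*(X')\to H^*(U')$, we obtain maps
$$H^*_c(U,\C_{\alpha})\to H^*(X')_{\alpha}\to H^*(U,\C_{\alpha})$$
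that are compatible with the mixed Hodge structures and with the ample class. The composition is an isomorphism. Hence the image $I$ of the first map is a direct summand, compatibly with the Hodge decomposition and the ample class. It follows that $I$, too, satisfies hard Lefschetz and the Hodge--Riemann relations. Its Hodge numbers are those of the Hodge filtration on $H^*(U,\C_{\alpha})$. By \cite[Theorem~3.2]{EV}, they are
$$h^{p,q}=\dim H^q\big(X,\Omega_X^p(\log E)\otimes\cL_{\alpha}\big).$$

On the Lefschetz summand of $I^n$ coming from primitive classes of type $(p,q)$, the form is definite of sign $(-1)^q$. Using $h^{p,q}=h^{n-q,n-p}$, we get
$${\rm sign}(U,\alpha)=\sum_{\substack{p+q\leq n\\ p+q\equiv n\ (2)}}(-1)^q\big(h^{p,q}-h^{p-1,q-1}\big)=\sum_{p+q\equiv n\ (2)}(-1)^qh^{p,q}.$$
By the same symmetry, the terms with $p+q\not\equiv n$ modulo $2$ cancel in $\chi_1(U,\alpha)=\sum_{p,q}(-1)^qh^{p,q}$.
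\end{proof}

A proper homotopy equivalence between connected oriented manifolds preserves the dimension and has degree $\pm1$. The two propositions now give the invariance result mentioned in the Introduction.

\begin{thm}\label{thm_invariance}
Let $U$ and $V$ be smooth quasi-projective varieties, such that $U$ has a proper morphism to a torus. Let $\varphi\colon V\to U$ be a proper homotopy equivalence, which we use to identify the first homology groups. For every rational subspace $L$ of dimension $\dim U$ and every basis $\be$ of $L\cap N$, we have
$$h_{\be}\big(\mu_L(V)\big)=\deg(\varphi)\cdot h_{\be}\big(\mu_L(U)\big).$$
\end{thm}

\begin{proof}
The hypothesis on $U$ implies that all its meridians $v_j$ are nonzero in $N$. Suppose that $\alpha$ is rational and that no $\alpha(v_j)$ is an integer. In this case the extension by zero of $\C_{\alpha}$ to the compactification equals its derived direct image. Hence $H^*_c(U,\C_{\alpha})\to H^*(U,\C_{\alpha})$ is an isomorphism.

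The map $\varphi$ induces isomorphisms on twisted cohomology, with and without compact supports, that are compatible with cup products. Therefore Proposition~\ref{prop_signature} applies to both $U$ and $V$, and gives
$$\chi_1(V,\alpha)=\deg(\varphi)\cdot\chi_1(U,\alpha).$$
Both sides are continuous outside a closed set of measure zero, hence they agree almost everywhere. By Proposition~\ref{prop_Fourier}, the rational functions $\Phi_L(V)$ and $\deg(\varphi)\Phi_L(U)$ agree on a Zariski dense set, and so they are equal. We conclude using Lemma~\ref{lem_limit}.
\end{proof}

\section{Varieties whose logarithmic forms come from a torus}

Let $f\colon X\dashrightarrow T$ be generically finite onto its image, with $\dim X=n$. The space $H^0\big(X,\omega_X(E)\big)$ is the same for all proper models $(X,E)$. We say that $f$ is \emph{tight} if
$$f^*\colon\wedge^nM_{\C}\to H^0\big(X,\omega_X(E)\big)$$
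is surjective for such a model. We denote by $F(f)\subseteq\wedge^nN_{\C}$ the annihilator of the kernel of $f^*$. Taking the iterated residue at a corner shows that
\begin{equation}\label{eq_F}
\mu_L(f)\neq 0\quad\Longrightarrow\quad\wedge^nL\subseteq F(f).
\end{equation}

Fix a primitive $v\in N$. We say that a proper model is \emph{adapted to $v$} if $f$ induces morphisms from $X$ to projective toric compactifications of $T$ and of $T/v$, such that $v$ and $-v$ generate rays in the fan of the first one. Every proper model is dominated by an adapted one. Given an adapted model, let $I_v$ be the set of those $i$ such that $v_i=k_iv$ for an integer $k_i$, necessarily nonzero, and such that $f_i\colon E_i\dashrightarrow T/v$ is generically finite onto its image.

\begin{prop}\label{prop_tight}
Suppose that $f$ is tight and that $Z_f$ has finite stabilizer. On a model adapted to $v$, the following hold:
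\begin{enumerate}
\item[i)] The map $f_i$ is tight for every $i\in I_v$.
\item[ii)] The sum of the subspaces $F(f_i)$, for $i\in I_v$, is direct.
\item[iii)] If $v\in L$, then
$$\mu_L(f)_{\pm v}=\sum_{i\in I_v,\ \pm k_i>0}|k_i|\cdot\mu_{L/\R v}(f_i).$$
Moreover, $\mu_{L/\R v}(f_i)\neq 0$ for at most one $i\in I_v$.
\end{enumerate}
\end{prop}

\begin{proof}
Let $D$ be the sum of the $E_j$ with $v_j\notin\Z v$. This is the reduced inverse image of the boundary of the compactification of $T/v$. In particular, $(E_i,D\vert_{E_i})$ is a proper model of $f_i$ for $i\in I_v$.

Since the stabilizer is finite, $X\dashrightarrow T/v$ is generically finite onto its image. By Lemma~\ref{lem_extension}, every section of $\omega_{E_i}(D\vert_{E_i})$ is the residue of a form with poles only along $D+E_i$. By tightness, this form is equal to $f^*\eta$ for an invariant form $\eta$. Its residue along the other $E_j$ with $j\in I_v$ is zero. Using (\ref{eq_residue}), we deduce that
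$$\wedge^{n-1}(v^{\perp})_{\C}\to\bigoplus_{i\in I_v}H^0\big(E_i,\omega_{E_i}(D\vert_{E_i})\big)$$
is surjective. This gives i), and dualizing gives ii).

Each cone $C_x$ is contained in a cone of the fan of the compactification of $T$. Hence $v\in C_x$ if and only if one of the generators of $C_x$ is of the form $v_i=k_iv$, with $k_i>0$. The corners with this property, for a given $i$, are precisely the corners of $(E_i,D\vert_{E_i})$, and the two indices differ by the factor $k_i$. If there is such a corner, then $f_i$ is generically finite onto its image, since some invariant form has nonzero iterated residue there. The same applies to $-v$, and we obtain the formula in iii). The last assertion follows from ii) and (\ref{eq_F}).
\end{proof}

\begin{cor}\label{cor_tight}
If $f$ is tight and $Z_f$ has finite stabilizer, then every $\mu_L(f)$ is sharp.
\end{cor}

\begin{proof}
We argue by induction on $n$, the case $n=0$ being trivial. By Proposition~\ref{prop_tight}, at most one of the germs at $\pm v$ is nonzero. A nonzero germ is a positive multiple of $\mu_{L/\R v}(f_i)$, for a tight map $f_i$. It is sharp if $Z_{f_i}$ has finite stabilizer, and it is cylindrical otherwise.
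\end{proof}

We will also need two facts about curves and surfaces.

\begin{lem}\label{lem_low}
Let $(X,E)$ be a proper model of a tight map.
\begin{enumerate}
\item[i)] If $n=1$, then up to a scalar the only linear relation among the $v_i$ is $\sum_iv_i=0$.
\item[ii)] If $n=2$, then every node of $E$ that lies on a cycle in the dual graph is a corner.
\end{enumerate}
\end{lem}

\begin{proof}
On a curve, any complex numbers with sum zero are the residues of a logarithmic form. By tightness they can be written as $\spn{m,v_i}$, with $m\in M_{\C}$. This gives i).

On a surface with dual graph $\Delta$, the double residue identifies ${\rm Gr}^W_4H^2(X\smallsetminus E,\C)$ with $H_1(\Delta,\C)$. This has type $(2,2)$, hence $F^2H^2=H^0\big(X,\omega_X(E)\big)$ surjects onto it (see \cite{Deligne}). Therefore, at a node of $E_i\cap E_j$ that lies on a cycle, some logarithmic form has nonzero double residue. By tightness, $v_i\wedge v_j\neq 0$.
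\end{proof}

\section{The case of hyperplane arrangements}

Let $\cA$ be an irreducible arrangement of $d$ hyperplanes in $\P^n$. Its linear forms embed $U=U_{\cA}$ as a closed subvariety of $T=(\C^*)^d/\C^*$, and $N=\Z^d/\Z(1,\ldots,1)$ is identified with $H_1(U,\Z)$. The ring $H^*(U,\C)$ is generated in degree one and only depends on $L(\cA)$; see \cite{OT}. Since logarithmic forms inject into cohomology \cite{Deligne}, the embedding $U\hookrightarrow T$ is tight.

The tropicalization of $U$ is the \emph{Bergman fan} $\Sigma$ of the matroid of $\cA$, with all multiplicities equal to $1$. We recall its coarse fan structure from \cite{AK,FS}. Let $P\subseteq\R^d$ be the convex hull of the indicator vectors of the bases of the matroid. Since $\cA$ is irreducible, we have $\dim P=d-1$, so the cones in the outer normal fan of $P$ are pointed cones in $N_{\R}$. Each face of $P$ is again the polytope of a matroid, and $\Sigma$ consists of the normal cones of the faces whose matroid has no loops. For a cone of dimension $k$, this matroid has $k+1$ connected components $B_0,\ldots,B_k$. The span of the cone consists of the vectors that are constant on each $B_i$.

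We call the $(n-1)$-dimensional cones of $\Sigma$ \emph{walls}. If a maximal cone $\sigma$ contains the wall $\tau$, then its \emph{normal vector} is the primitive generator of the image of $\sigma$ in $N_{\R}/\spn{\tau}$.

\begin{lem}\label{lem_Bergman}
The fan $\Sigma$ has the following properties:
\begin{enumerate}
\item[i)] Distinct maximal cones have distinct spans.
\item[ii)] Each wall lies in at least three maximal cones. The sum of their normal vectors is zero, and this is the only relation among them, up to a scalar. For distinct walls with the same span, the subspaces spanned by the normal vectors are independent.
\item[iii)] Any two maximal cones containing a cone $\rho$ are connected by a chain of maximal cones in which consecutive ones share a wall containing $\rho$.
\item[iv)] The primitive generators of the rays of $\Sigma$ generate $N$.
\item[v)] Let $\psi$ be a real function on $\Sigma$ that is linear on each cone. Suppose that for every wall, $\psi$ agrees with a single linear function on all maximal cones containing that wall. Then $\psi$ is the restriction of a linear function on $N_{\R}$.
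\end{enumerate}
\end{lem}

\begin{proof}
The sets $B_i$ and their ranks determine the affine span of a face, and hence the face. For a maximal cone all ranks are $1$, which gives i). For a wall, one component $B$ has rank $2$ and the others have rank $1$. Being connected, $B$ has at least three parallel classes. The normal vectors are the indicator vectors of these classes. They lie in the summand indexed by $B$ of
$$N_{\R}/\spn{\tau}=\bigoplus_i\R^{B_i}/\R(1,\ldots,1).$$
Distinct walls with the same span have distinct sets $B$, and we obtain ii).

The star of $\rho$ is a product of Bergman fans. These are connected in codimension one, since each is subdivided by the cone over the order complex of the proper part of a geometric lattice \cite{AK}. This gives iii).

For iv), let $Q_0\subset Q_1\subset\cdots\subset Q_n=P$ be a saturated chain of faces, where $Q_0$ corresponds to a maximal cone $\sigma$. Let $u_j$ be the primitive normal of a facet containing $Q_{j-1}$ but not $Q_j$. Let $r_j$ be an edge vector of $Q_j$ that is not parallel to $Q_{j-1}$. The edge vectors of $P$ are differences of two coordinate vectors, and the facet normals are represented by $0/1$ vectors. The matrix $(\spn{r_i,u_j})$ is thus triangular, with diagonal entries $\pm1$. Hence the $u_j$, which generate rays of $\sigma$, form a basis of $N\cap\spn{\sigma}$. Since $\Sigma$ contains all coordinate vectors, iv) follows.

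Finally, $\psi$ defines a class of degree one in the Chow ring of the matroid, and this class is zero if and only if $\psi$ is linear. The hypothesis says that its product with the class of each $(n-1)$-dimensional cone of the above subdivision is zero. These classes span the part of degree $n-1$, so v) follows from Poincar\'{e} duality for this ring (see \cite{AHK}).
\end{proof}

We now show that among tight maps, the Hadwiger invariants characterize $\Sigma$.

\begin{prop}\label{prop_main}
Let $f\colon X\dashrightarrow T$ be a tight map, with $\dim X=n$, such that
$$\big|h_{\be}\big(\mu_L(f)\big)\big|=\big|h_{\be}\big(\mu_L(U)\big)\big|\quad\text{for all $L$ and $\be$}.$$
Then $f$ is birational onto $Z_f$, and there is an automorphism $g$ of the algebraic group $T$ such that the tropicalization of $g(Z_f)$ is $\Sigma$, with all multiplicities equal to $1$.
\end{prop}

\begin{proof}
\emph{Step 1: the maximal cones.} Some Hadwiger invariant is nonzero, hence $Z_f$ has finite stabilizer. We apply Corollary~\ref{cor_tight}, Lemma~\ref{lem_sharp} and Lemma~\ref{lem_Bergman}~i). They show that $\mu_L(f)=0$ unless $L$ is the span of a maximal cone $\sigma$ of $\Sigma$, and that in this case
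$$\mu_L(f)=\one_{g_{\sigma}\sigma}$$
for a flip $g_{\sigma}$ of $\sigma$. We need to show that the $g_{\sigma}$ are the restrictions of one linear map.

\smallskip

\emph{Step 2: gluing along walls.} Let $\sigma_1,\ldots,\sigma_k$ be the maximal cones containing a wall $\tau$. Consider the balancing condition for $f$ at a general point $p$ of $g_{\sigma_1}\tau$. It is a relation, with coefficients $0$ or $\pm1$, among the normal vectors at the walls with span $\spn{\tau}$. The coefficient of $\sigma_j$ is nonzero exactly when $p\in g_{\sigma_j}\tau$. It is then the sign by which $g_{\sigma_j}$ acts on $\spn{\sigma_j}/\spn{\tau}$.

By Lemma~\ref{lem_Bergman}~ii), these $k$ coefficients are equal. We denote their common value by $\epsilon(\tau)$. By symmetry, the cones $g_{\sigma_j}\tau$ coincide, so the $g_{\sigma_j}$ agree on $\spn{\tau}$. Lemma~\ref{lem_Bergman}~iii) now implies that the $g_{\sigma}$ glue to a map $g\colon\Sigma\to N_{\R}$ that is linear on each cone. If $n=1$, then $g=\pm{\rm id}$. In Steps 3--5 we assume that $n\geq 2$.

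\smallskip

\emph{Step 3: passing to the boundary.} For a cone $\rho$ of $\Sigma$, we use a bar for images in $N_{\R}/\spn{\rho}$. We claim that if $\dim\rho\leq n-1$, then there is a tight map $f_{\rho}$, from a variety of dimension $n-\dim\rho$ to the corresponding quotient of $T$, such that
\begin{equation}\label{eq_star}
\mu_{\spn{\overline{\sigma}}}(f_{\rho})=\one_{\overline{g\sigma}}\quad\text{for every maximal cone $\sigma\supseteq\rho$}.
\end{equation}
For $\rho=0$ we take $f$. Suppose that we have $f_{\rho}$ and that $\rho$ is a facet of a cone $\rho'$ of dimension at most $n-1$. The weights in (\ref{eq_star}) are not cylindrical, so Proposition~\ref{prop_tight} applies to $f_{\rho}$ and to the primitive generator $v$ of $\overline{g\rho'}$. For every maximal cone $\sigma\supseteq\rho'$, the germ of (\ref{eq_star}) at $v$ comes from a single index $i(\sigma)\in I_v$, and $k_{i(\sigma)}=1$.

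Let $\sigma_1,\ldots,\sigma_k$ be the maximal cones containing a wall $\tau\supseteq\rho'$. By Lemma~\ref{lem_Bergman}~ii), the top exterior powers of the spaces $\spn{\sigma_j}/\spn{\rho'}$ form a minimal dependent set of lines. It follows from (\ref{eq_F}) and Proposition~\ref{prop_tight}~ii) that all $i(\sigma_j)$ are equal. By Lemma~\ref{lem_Bergman}~iii), the index $i(\sigma)$ is independent of $\sigma$. The corresponding divisor gives $f_{\rho'}$.

\smallskip

\emph{Step 4: boundary surfaces.} Fix a cone $\rho$ of dimension $n-2$. Let $\Gamma$ be the graph whose vertices are the walls containing $\rho$ and whose edges are the maximal cones containing $\rho$. By Lemma~\ref{lem_Bergman}, it is a connected simple graph in which every vertex has at least three neighbors. For a vertex $\tau$, let $v_{\tau}$ be the primitive generator of $\overline{g\tau}$. Let $\tau_1,\ldots,\tau_k$ be its neighbors, and choose $c_j>0$ such that $c_jv_{\tau_j}$ is primitive modulo $\R v_{\tau}$. By Step 2, the only relation among these $k+1$ vectors has the form
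\begin{equation}\label{eq_b}
\sum_{j=1}^kc_jv_{\tau_j}=b_{\tau}v_{\tau}.
\end{equation}
We claim that
\begin{equation}\label{eq_index}
\text{if $\tau\neq\tau'$ are not adjacent and $b_{\tau}<0$, then $b_{\tau'}>0$.}
\end{equation}

Take a proper model $(S,E)$ of $f_{\rho}$, with dual graph $\Delta$. We first find $\Gamma$ inside $\Delta$. Parts i) and ii) of Proposition~\ref{prop_tight} apply to the components of $E$ that contain a corner, since we can pass to their strict transforms on an adapted model.

By (\ref{eq_star}), for each edge $\sigma$ the cones $C_x$ that span $\spn{\overline{\sigma}}$ subdivide $\overline{g\sigma}$. If two of them share a ray, then this ray comes from the same component of $E$ for both corners, by (\ref{eq_F}) and Proposition~\ref{prop_tight}~ii). These corners thus form a chain in $\Delta$. By the argument in Step 3, the chains of all edges at a vertex $\tau$ end at the same component $E_{\tau}$.

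On each component occurring in a chain, the corners just described at that point of the chain give linearly dependent vectors. By Lemma~\ref{lem_low}~i), this component has no other corners. It follows that the chains form a subdivision $\Gamma'\subseteq\Delta$ of $\Gamma$, and that no other edge of $\Delta$ meeting $\Gamma'$ is a corner. By Lemma~\ref{lem_low}~ii), no such edge lies on a cycle. Hence every simple path in $\Delta$ between two vertices of $\Gamma'$ stays in $\Gamma'$.

Suppose now that $\tau$ and $\tau'$ are as in (\ref{eq_index}), but that $b_{\tau'}\leq 0$. Since $b_{\tau}\neq 0$, the $v_{\tau_j}$ are linearly independent. We can thus choose a character $m$ that is negative on all of them and nonzero on the vector of every component of $E$. By (\ref{eq_b}), we have $\spn{m,v_{\tau}}>0$. The relation (\ref{eq_b}) at $\tau'$ shows that $\spn{m,v_{\tau''}}>0$ for some vertex $\tau''$ that is equal or adjacent to $\tau'$. Note that $\tau''\neq\tau$.

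Let $D_0$ and $D_{\infty}$ be the divisors of zeros and poles of $f_{\rho}^m$. They are linearly equivalent and have no common component, so $D_0$ is nef. They meet, since the sign of $m$ changes along the chain from $E_{\tau}$ to $E_{\tau_1}$. Thus $D_0^2>0$, and the support of $D_0$ is connected by the Hodge index theorem. We get a simple path from $E_{\tau}$ to $E_{\tau''}$ along which $m$ is positive. This path stays in $\Gamma'$, so it passes through some $E_{\tau_j}$. This contradiction proves (\ref{eq_index}).

The same argument applies to the tight map $U\hookrightarrow T$, with $g={\rm id}$. We denote the corresponding numbers by $b^0_{\tau}$. They satisfy (\ref{eq_index}) as well.

\smallskip

\emph{Step 5: linearity.} In the setting of Step 4, call the sign by which $g$ acts on $\spn{\tau}/\spn{\rho}$ the \emph{color} of the vertex $\tau$. All neighbors of $\tau$ have color $\epsilon(\tau)$. Suppose that some vertex has color different from that of its neighbors. Since $\Gamma$ is connected, the same holds for every vertex, and (\ref{eq_b}) gives $b_{\tau}=-b_{\tau}^0$ for all $\tau$.

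We claim that in this case all $b^0_{\tau}$ vanish. A neighbor of $\tau$ has two further neighbors $\tau'$ and $\tau''$. The vertices $\tau,\tau',\tau''$ have the same color, so no two of them are adjacent. If $b^0_{\tau}<0$, then $b^0_{\tau'}$ and $b^0_{\tau''}$ are positive. Hence $b_{\tau'}$ and $b_{\tau''}$ are both negative, contradicting (\ref{eq_index}). If $b_{\tau}^0>0$, we exchange the roles of $b$ and $b^0$. This proves the claim.

Now let $\tau$ be any wall, contained in the maximal cones $\sigma_1,\ldots,\sigma_k$, and put $\epsilon=\epsilon(\tau)$. Lift the normal vectors to vectors $w_j\in\spn{\sigma_j}$ with $g_{\sigma_j}w_j=\epsilon w_j$, and let $s=\sum_jw_j\in\spn{\tau}$. By Lemma~\ref{lem_Bergman}~ii), the $g_{\sigma_j}$ are the restrictions of one linear map if $s$ lies in the $\epsilon$-eigenspace of $g$ on $\spn{\tau}$.

We can write $\tau=\tau_{\epsilon}\oplus\tau_{-\epsilon}$, with the two cones lying in the two eigenspaces. If $\tau_{-\epsilon}=0$, there is nothing to check. Otherwise, let $\rho$ be the sum of $\tau_{\epsilon}$ and a facet of $\tau_{-\epsilon}$. In the graph of $\rho$, the vertex $\tau$ has color $-\epsilon$ and its neighbors have color $\epsilon$. The $\overline{w}_j$ therefore lie on the rays of the neighbors, and $b^0_{\tau}=0$ says that $s\in\spn{\rho}$. The spans of the facets of the pointed cone $\tau_{-\epsilon}$ intersect in zero, hence $s\in\spn{\tau_{\epsilon}}$, as required.

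\smallskip

\emph{Conclusion.} By Lemma~\ref{lem_Bergman}~v), the map $g$ is the restriction of a linear map on $N_{\R}$. It acts by $\pm1$ on each ray of $\Sigma$, so it is an involution of $N$ by Lemma~\ref{lem_Bergman}~iv). We thus get an automorphism of $T$ with $\mu_L(g\circ f)=\mu_L(U)$ for every $L$. Since these weights only take the values $0$ and $1$, both assertions follow from Lemma~\ref{lem_trop}.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm_main}]
We identify the homology and cohomology of $V$ with those of $U=U_{\cA}$. Let $X$ be a smooth projective compactification of $V$, with simple normal crossing boundary $E$. By Theorem~\ref{thm_invariance}, we have $\mu_{\spn{\sigma}}(V)\neq 0$ for every maximal cone $\sigma$ of $\Sigma$. Hence the meridians $v_i$ of $V$ span $N_{\R}$, and therefore $H^1(X,\C)=0$. In particular, ${\rm Pic}(X)$ injects into $H^2(X,\Z)$.

For $m\in M=H^1(V,\Z)$, the divisor $\sum_i\spn{m,v_i}E_i$ has trivial cohomology class, by the Gysin sequence. It is thus the divisor of a unit on $V$, whose class in $H^1(V,\Z)$ is $m$. Doing this for a basis of $M$, we obtain a morphism $f\colon V\to T$ that induces the identity on $N$. We have $\mu_L(f)=\mu_L(V)$ for all $L$.

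The cohomology of $V$ is generated in degree one, hence $H^*(T,\C)\to H^*(V,\C)$ is surjective. Since logarithmic forms inject into cohomology, we see that
\begin{equation}\label{eq_all_forms}
f^*\colon\wedge^nM_{\C}\to H^0\big(X,\omega_X(E)\big)\quad\text{is surjective.}
\end{equation}
This map is nonzero, so $f$ is generically finite onto its image. After blowing up in the boundary, we may assume that $f$ extends to a morphism to a projective toric compactification of $T$. Let $D\leq E$ be the reduced inverse image of the toric boundary. The pair $(X,D)$ is a proper model, and (\ref{eq_all_forms}) shows that $f$ is tight.

We now apply Theorem~\ref{thm_invariance} and Proposition~\ref{prop_main}. After composing with an automorphism of $T$, we may assume that $f$ is birational onto a subvariety $Z\subseteq T$ that has the same weighted tropicalization as $U$. The degree of the closure in $\P^{d-1}$ of a subvariety of $T$ is determined by its weighted tropicalization. Hence the closure of $Z$ is a linear space (compare \cite{KP}). Since the Bergman fan determines the matroid, we have $Z=U_{\cB}$ for an arrangement with $L(\cB)\simeq L(\cA)$. The map $H^*(Z,\C)\to H^*(V,\C)$ is a surjection between spaces of the same dimension, hence an isomorphism.

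It remains to prove that $f\colon V\to Z$ is an isomorphism. Let $Y=X\smallsetminus D$, so that $V\subseteq Y$ and $f$ extends to a proper birational morphism $\pi\colon Y\to Z$.

We first show that every component $G$ of $E-D$ is contracted by $\pi$. Otherwise, some invariant $(n-1)$-form pulls back to a nonzero section of $\omega_G(D\vert_G)$. Lemma~\ref{lem_extension} then gives a section of $\omega_X(E)$ with a pole along $G$. This contradicts (\ref{eq_all_forms}), since $f$ is regular on $Y$.

We next show that no $\pi$-exceptional prime divisor $G$ meets $V$. The group $H^2(V,\Q)$ is a quotient of $H^2(T,\Q)$, hence it is pure of weight $4$. The restriction from $H^2(X,\Q)$ is therefore zero, and $H^2(X,\Q)$ is spanned by the classes of the $E_i$. If $G$ met $V$, there would be a rational function whose divisor on $V$ is a positive multiple of $G$. By the previous paragraph, its divisor on $Y$ is $\pi$-exceptional. This function is thus a unit on $Z$, and so also on $Y$, a contradiction.

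Since $Z$ is smooth, the exceptional locus of $\pi$ has pure codimension one. We conclude that $f\colon V\to Z$ is an open immersion. It induces an isomorphism in cohomology, hence the Borel--Moore homology of $Z\smallsetminus V$ vanishes. A nonempty closed algebraic subset has a nonzero fundamental class, and thus $V=Z$.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor_main}]
The variety $M_{0,m}$ is the complement in $\P^{m-3}$ of the arrangement of the complete graph on $m-1$ vertices, which is irreducible. A graphic matroid has a unique realization over $\C$, up to projective equivalence \cite{BL}. The assertion thus follows from Theorem~\ref{thm_main}.
\end{proof}

\section{Examples: products of curves}

We end by checking the formulas of Section~4 in dimension one and by illustrating the hypotheses in Theorem~\ref{thm_main}.

\begin{eg}
Let $U$ be the complement of $d\geq 3$ points in $\P^1$, with meridians $v_1,\ldots,v_d$. If $k=\sum_j\{\alpha(v_j)\}$, then $\cL_{\alpha}\simeq\cO_{\P^1}(-k)$, and
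$$\chi_y(U,\alpha)=(1-k)+(d-1-k)y.$$
The Fourier coefficient at $\ell v_j$, for $\ell\neq 0$, is $(1+y)/(2\pi i\ell)$, as predicted by Proposition~\ref{prop_Fourier}. For general $\alpha$ the signature is $d-2k$, and its jumps detect the meridians. For $d=2$ we have $v_1=-v_2$ and the two contributions cancel. This is the kind of cancellation that Corollary~\ref{cor_tight} excludes.
\end{eg}

\begin{eg}\label{eg_product}
Let $C=\P^1\smallsetminus\{0,1,\infty\}$. The surface $C\times C$ is the complement of an irreducible arrangement of five lines. Complex conjugation on the second factor is a homeomorphism whose action on $N_{\R}$ takes $\Sigma$ neither to $\Sigma$ nor to $-\Sigma$. The involution $g$ in Proposition~\ref{prop_main} can thus be different from $\pm{\rm id}$.

The variety $C^3$ is the complement of the arrangement of the graph made of three triangles with a common edge. It is also the complement of the arrangement of a triangulated pentagon. The two lattices are not isomorphic. Hence for $n\geq 3$, the theorem of Jiang and Yau can only hold after changing the embedding of the complement in $\P^n$.
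\end{eg}

\begin{eg}\label{eg_sharp}
Let $C'$ be an elliptic curve with one point removed. It is homotopy equivalent to $C$, so properness is needed in Theorem~\ref{thm_main}. Both $C\times\R$ and $C'\times\R$ are diffeomorphic to the interior of a handlebody of genus two. Therefore $C\times\C^*$ and $C'\times\C^*$ are diffeomorphic. The first surface is the complement of the reducible arrangement $xy(x-y)z=0$, while the second one is not rational. Thus irreducibility is needed as well.
\end{eg}

\end{document}
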